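# Reaching Plurality Consensus on the Line via Asynchronous Local Updates

Claude

*Autonomous unpublished manuscript*

## Abstract

We ask whether agents on the infinite line can learn the most likely opinion when they share no clock and remember nothing but their current opinions. Each agent starts with an independent opinion out of $q$ alternatives. When its Poisson clock rings, it replaces its opinion by a fixed function of the opinions within a fixed distance. For every $q\ge2$ we construct one such function with the following property: for every fully supported initial distribution with a unique most likely opinion, each agent holds that opinion with probability tending to one. For $q=2$ this solves the density classification problem of Bušić, Fatès, Mairesse and Marcovici on $\mathbb Z$ in its asynchronous form. They solved it on $\mathbb Z^d$ for $d\ge2$ and on regular trees, and left the line open.

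## 1 Introduction

Suppose that the members of a large population form opinions independently, and that one opinion is more likely than every other. A single global count would identify it. Populations rarely hold such counts. An individual sees a few others, revises her view at her own pace, and may keep no record of the past. Can a local habit of revision still bring everyone to the most likely opinion?

The line is a severe test. A block of like-minded agents can be changed only from its two ends. An agent at the border between two long blocks sees the same picture whichever opinion is more common overall. The evidence needed to move that border must come from far away. It must also travel through the agents' opinions, which are the very things that should become unanimous.

Bušić, Fatès, Mairesse and Marcovici [1] formalized this as the *density classification problem* on infinite networks. Opinions are initially independent bits, equal to $1$ with probability $p$. One seeks a single local rule, using no extra states, that drives the law of the system to all ones when $p>1/2$ and to all zeros when $p<1/2$. They consider both synchronous rules and asynchronous ones, in which a single agent updates at a time. They found rules of both kinds on $\mathbb Z^d$ for $d\ge 2$ and on regular trees, and of neither kind on $\mathbb Z$.

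We solve the asynchronous problem on the line, and we do so for any number of alternatives.

**Theorem (Informal):** For every $q\ge 2$ there is a deterministic finite-range rule on $q$ opinions under which asynchronous updates on $\mathbb Z$ converge in law to consensus on the most likely initial opinion, however small its advantage.

The rule does not depend on the initial distribution. It is an engineered rule, with radius $306$ when $q=2$, and we do not propose it as a model of behavior.

**Our Techniques.** Our proof resembles the two-part argument that Feldman, Immorlica, Lucier and Weinberg [2] gave for asynchronous majority dynamics on sparse expanders. They first fix the update schedule and trace which private signals can have influenced an agent, which yields independence and hence a lead for the correct opinion. They then compare that lead with a biased random walk, whose drift comes from expansion.

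The line has no expansion, so we obtain the drift from the independence itself. Certain rare patterns in the initial opinions act as *runners*. A runner travels to the right and carries one initial opinion as its signal. As it passes, it shifts each border between two long blocks by one step in favor of that signal. Tracing influence, we show that nothing a runner reads depends on its own signal. Each end of a long block of the most likely opinion therefore performs a biased random walk outward.

The runners must eventually disappear, yet infinitely many must pass each agent. We achieve both with stationary *traps*, which are exactly as frequent as runners. A runner and a trap destroy each other, and they pair up like brackets, whatever the timing of the updates.

The remaining work is to implement all this by changing one opinion at a time. The rule must cope with an initial configuration that contains every pattern, including runners that appear to be halfway through a move.

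### 1.1 Related Work

Density classification was first studied on finite rings. Land and Belew [3] showed that no binary cellular automaton classifies all inputs on all rings. Fatès [4] gave randomized rules of arbitrary precision, with a parameter that depends on the ring size. On infinite lattices, Cox and Durrett [5] raised the question for asynchronous systems under the name of bifurcation.

The closest work is [1]. Its solutions on $\mathbb Z^2$ use Toom's rule and planar percolation, and its solutions on trees use recursive majorities of independent bits. On $\mathbb Z$ it offers candidates supported by simulation, and a solution to a relaxed problem with a larger alphabet. Taati [6] proved that the Gács–Kurdyumov–Levin automaton and the modified traffic automaton classify correctly when $p$ is close to $0$ or $1$. The problem on $\mathbb Z$ is listed as open in [6] and [7].

These candidates are synchronous. The usual asynchronous simulation of a synchronous rule [8] keeps extra states at every site, so it is not available here. We know of no earlier asynchronous classifier on $\mathbb Z$, and of no plurality classifier on any $\mathbb Z^d$ for $q\geq3$. Plurality dynamics on finite expanders, with a sufficient initial advantage, were analyzed by Mossel, Neeman and Tamuz [9].

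Several of our ingredients are borrowed. Hellouin de Menibus and Sablik [10] steer synchronous automata to prescribed limit measures using computations of vanishing density, and they encode auxiliary states as words. Our words form a non-overlapping code in the style of Gilbert [11]. Runners and traps are balanced by von Neumann's trick of comparing $01$ with $10$ [12]. Their pairing is that of ballistic annihilation [13].

## 2 Model and Preliminaries

The agents, also called *cells*, are the integers. Opinions are letters of $A=\{0,\dots,q-1\}$, and $C^t(v)$ is the opinion of $v$ at time $t\ge0$. The initial opinions are independent with law $\pi$. We assume that all entries of $\pi$ are positive and that the largest is attained at a single letter $c$. Put
$$\gamma=\pi_c-\max_{b\ne c}\pi_b>0 .$$

A *rule of radius $\rho$* is a function $f:A^{2\rho+1}\to A$. Each cell has an independent Poisson clock of rate one. When the clock of $v$ rings, its opinion becomes $f$ of the current opinions on $[v-\rho,v+\rho]$.

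The process is well defined [14]. In each unit of time there are, almost surely, arbitrarily long stretches of silent cells on both sides of the origin. They cut the line into finite pieces that do not interact. We may therefore argue one update at a time. Almost surely every clock rings infinitely often, and only finitely often in any bounded period.

**Definition 1.** (Classifier) A rule is a *plurality classifier* if $\Pr[C^t(v)=c]\to1$ as $t\to\infty$, for every $v$ and every $\pi$ as above.

By a union bound, this is the same as weak convergence to the all-$c$ configuration. For $q=2$ it is the requirement of [1], provided the two constant configurations are fixed. Our rule fixes every constant configuration.

**Definition 2.** (Summary) A word is *simple* if it has at most one pair of adjacent unequal letters. The *summary* $\kappa(u)$ of a word $u$ is a simple word of the same length. If $u$ begins and ends with the same letter, $\kappa(u)$ repeats that letter. Otherwise $\kappa(u)$ is the initial run of $u$ followed by copies of the last letter of $u$.

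In both cases $\kappa(u)$ agrees with $u$ on the initial run and on the final run of $u$.

## 3 Examples

Two examples show what a classifier has to overcome and what ours will imitate.

**Local Majority.** Let $q=2$, and let each agent take the majority of the $2\rho+1$ opinions around it. A block of $\rho+1$ equal opinions never changes. Wrong blocks occur with positive density, so the rule fails. These are the analogues of the blocking pairs that prevent consensus on the cycle in [2].

**A Line with a Broadcaster.** Suppose that in each round an outside source announces a fresh sample $s$ from $\pi$. Every agent with a neighbor holding $s$ adopts $s$, and the others keep their opinions.

Consider a long block of $c$'s. Its interior does not change. Each end advances if $s=c$, and it retreats only if $s\ne c$ is the opinion just outside that end. Since $s$ is independent of that opinion, each end has outward drift at least $\gamma$. A long block is thus likely to take over the line.

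Our rule replaces each broadcast by the passage of a runner.

## 4 Plurality and Consensus

**Theorem 1.** *For every $q\ge2$ there is a plurality classifier on $\mathbb Z$. For $q=2$ its radius may be taken to be $306$.*

Section 4.1 defines the rule and shows that it never creates a runner or a trap. Section 4.2 shows that all of them are eventually deleted, although infinitely many runners pass every cell. Section 4.3 follows one block of $c$'s through these passages and shows that it covers the line.

### 4.1 Tokens and the Update Rule

Let $k$ be the least positive integer with $2^k\ge 2q(q-1)(19+4k)$, and set
$$w=19+4k,\qquad n=w-1 .$$
For $q=2$ we have $k=8$ and $w=51$. There are at most $2q(q-1)w$ simple words of length $2w$. Fix a surjection from $\{0,1\}^k$ onto them, and give each of them one preimage as its *name*.

A *codeword* is a word of length $w$ of the form
$$0011101\;y_1\,1\;y_2\,1\,\cdots\,y_{2k+6}\,1,$$
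with the following fields.

| Field | Letters | Values |
|---|---|---|
| signal $s$ | $y_1$ | any letter of $A$ |
| type | $y_2y_3$ | $01$ (*runner*) or $10$ (*trap*) |
| flag | $y_4$ | $0$ (*live*) or $1$ (*spent*) |
| progress bits | $y_5,y_6$ | any bits |
| two registers | the remaining $2k$ | $k$ bits each |

Every codeword starts with $00$, contains $00$ nowhere else, and ends with $1$. It has at least four pairs of adjacent unequal letters, because the prefix gives three and the type field gives two more.

A *token at position $a$* is an occurrence of a codeword on $[a,a+n]$.

**Lemma 1.** *Distinct tokens are disjoint.*

*Proof.* Suppose there are tokens at $a$ and $b$ with $a<b\le a+n$. Cell $b$ holds $0$, so it is not the last cell of the first token. Then that token contains $00$ at cells $b,b+1$, which is impossible. ∎

We use three notions.

- A runner at $a$ and a trap at $b$ are *partners* if $a<b<a+2w$. Partners are consecutive tokens, so a token has at most one partner.
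- A runner is *free* if it is live, has no partner, and the next token on its right is a live trap or lies at distance at least $4w$. (A missing token counts as infinitely far.) The next token is then at distance at least $2w$ in either case.
- A runner at $a$ is *clear* if no token has its position in $[a-3w,a-1]$.

For a runner at $a$, define the blocks behind it and ahead of it,
$$J(a)=[a-n,a-1],\qquad K(a)=[a+w,a+2n].$$
Its first register encodes a simple word $U$, whose letters we index by the cells $[a-w,a+n]$. This is the runner's record of what those cells held before it arrived.

Each token *requests* at most one change of one cell, as follows.

1. A live token that has a partner requests that its flag become spent.
2. A spent token at $a$ that has no live partner requests that cell $a+3$ become $0$. We call this change a *deletion*.
3. A free runner at $a$ makes a request according to its stage, as described next.

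Other tokens make no request.

**Restore stage** ($y_5=0$). If the runner is not clear, it requests $y_5=1$. If it is clear, define a word $z$ on $J(a)$ by
$$z_x=\begin{cases}s&\text{if }U_{x-1}=s\text{ or }U_{x+1}=s,\\ U_x&\text{otherwise.}\end{cases}\tag{1}$$
If placing $z$ on $J(a)$ would produce a codeword whose last cell is in $J(a)$, replace $z$ by the all-zero word. In either case $z$ is simple. The request is the first of the following that applies.

- If $J(a)$ holds $z$, set $y_5=1$.
- If $J(a)$ holds a possibly empty prefix of $z$ followed by zeros, correct the leftmost cell that differs from $z$.
- Otherwise, set the rightmost nonzero cell of $J(a)$ to $0$.

**Read stage** ($y_5=1$, $y_6=0$). Let $u$ be the word on $[a-1,a+2n]$ that agrees with $U$ on $[a-1,a+n]$ and with the current configuration on $K(a)$. If the second register differs from the name of $\kappa(u)$, the runner requests the correction of its leftmost wrong bit. Otherwise it requests $y_6=1$.

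**Write stage** ($y_5=y_6=1$). The target is a codeword on $[a+n,a+2n]$. It is that of a live runner with the same signal and with $y_5=y_6=0$. Its first register equals the present second register, and its second register is zero. The request is the first of the following that applies.

- Correct the leftmost wrong cell of $K(a)$ whose target letter is nonzero.
- Correct the leftmost wrong cell of $K(a)$.
- Set cell $a+n$ to $0$.

The last change is a *hop*. It destroys the token at $a$ and completes the one at $a+n$ in a single update.

A requested cell lies either in the requesting token or in one of the two gaps next to it. It never lies in another token. If two tokens at $a<b$ requested the same cell, they would be consecutive runners and that cell would lie in $K(a)\cap J(b)$. This set is empty, since $b\ge a+4w$ when the first runner is free.

**The rule $f$ gives a cell the value requested for it, if there is one, and otherwise leaves it unchanged.** A token at $a$ requests a cell in $[a-n,a+2n]$, and its request depends only on the cells in $[a-3w,a+5w]$. So $f$ has radius $6w$. Constant configurations contain no tokens and are fixed.

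**Lemma 2.** *A deletion removes the requesting token, and a hop moves it from $a$ to $a+n$. No update otherwise changes the set of token positions.*

*Proof.* The changed cell $x$ lies in no other token, so no other token is destroyed. A new token must contain $x$. Suppose that an unintended one appears at position $b$.

*Field changes and hops.* After the update, $x$ lies in the requesting token. Lemma 1 excludes any other token containing $x$.

*Deletions.* The cells from $a$ onward now begin $00101$, so $b\ne a$. No $00$ starts at $a+1$, $a+2$ or $a+3$, so $b<a$. But then the new token contains $00$ at cells $a,a+1$, which is impossible.

*Changes in $K(a)$.* The token at $a$ is still present, so $a+w\le b\le x$. If $x$ received a nonzero letter, then $b+1<x$, and all cells of $K(a)$ left of $x$ with nonzero targets are correct. If $x$ received $0$, then all cells of $K(a)$ with nonzero targets are correct, including the last one. In both cases $b$ and $b+1$ lie in $K(a)$ and both have target $0$. The target contains no such pair.

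*Changes in $J(a)$.* The new token is disjoint from the token at $a$. It therefore ends with a $1$ in $J(a)$, at or after $x$. All cells of $J(a)$ after $x$ hold $0$, so it ends at $x$, and $x$ did not receive $0$. Hence $J(a)$ agrees with $z$ up to $x$, and $z$ is not the all-zero word. Placing $z$ on $J(a)$ would then produce a codeword ending in $J(a)$, contrary to the choice of $z$. ∎

We can now follow each token from time $0$ until its deletion. Tokens keep their order, types and signals, and only runners move.

**Lemma 3.**

*(a) While a token is at $b$, the tokens on its left change only cells less than $b$. From then on, that token itself changes only cells at least $b-n$.*

*(b) Once a runner has been free at $a$, no token on its right ever again changes a cell at most $a+2n$.*

*(c) A clear runner stays clear. While it is at $a$, no other token changes a cell of $[a-2n,a-1]$. Every runner that has hopped three times is clear.*

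*Proof.* Part (a) follows from the location of requests and the fact that positions never decrease.

For (b), let the next token be at $b$. If $b\ge a+4w$, apply (a). Otherwise it is a trap with $b\ge a+2w$, and a trap changes only its own cells. Tokens beyond it are at positions at least $b+w$, and so change only cells greater than $b$.

For (c), consider the token just to the left of a runner at $a$. It can be free only at a position at most $a-4w$. In that case it changes only cells less than $a-2n$, and it hops to a position less than $a-3w$. If the runner is clear, that token's own cells are also less than $a-2n$. Together with (a), this proves the first two assertions.

Finally, the distance from a runner to the preceding token starts at $w$ or more. It grows by $n$ at each hop of the runner, and it can shrink only to a value above $3w$. Since $w+3n>3w$, three hops suffice. ∎

### 4.2 Matching and Extinction

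**Lemma 4.** *At time $0$ there are almost surely infinitely many tokens in both directions, and the successive gaps between their positions are independent and identically distributed. Condition on the positions and on all letters outside tokens. Then all fields of all tokens are independent, the signals have law $\pi$, the types are uniform, and the flags have a common law.*

*Proof.* Every codeword has positive probability. Given a token at $a$, Lemma 1 shows that the later tokens are determined by the cells greater than $a+n$, and the earlier ones by the cells less than $a$. So the positions form a renewal process.

Replacing a token by another codeword creates and destroys no other token, again by Lemma 1. Under the conditioning, the tokens are therefore independent, and each codeword has probability proportional to the product of the $\pi$-weights of its letters. The set of codewords is a product over the fields. The two types have the same weight $\pi_0\pi_1$. ∎

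Call a token *active* if at time $0$ it is live and has no partner, and *inert* otherwise. Regard active runners as opening brackets and active traps as closing brackets, and *match* them in the usual way.

**Lemma 5.** *Almost surely every active token is matched, and every finite interval that meets no token at time $0$ is enclosed by infinitely many matched pairs.*

*Proof.* Give weight $+1$ to active runners, $-1$ to active traps and $0$ to inert tokens. Cut the sequence of tokens wherever consecutive positions differ by at least $2w$. By Lemma 4, the successive clusters in either direction are finite, independent and identically distributed. Initial partners lie in the same cluster.

Reverse a cluster and exchange the two types. This preserves the law of the cluster and preserves partnerships, and it negates the total weight. The total weight is thus symmetric. It is not identically zero, since a cluster may be a single live token.

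A nondegenerate symmetric random walk is unbounded above and below. So the partial sums of the weights have this property in both directions from any point, and every bracket is matched. Given an interval, the token at which the sum going left first reaches $j$ is matched with the token at which the sum going right first reaches $-j$. This holds for every $j\ge1$. ∎

**Proposition 1.** *Almost surely the following hold.*

*(a) Every inert token is deleted without moving.*

*(b) If an active runner is live and has no partner, and the next token is a live trap, then the two are matched.*

*(c) The tokens of every matched pair eventually become partners and are deleted.*

*Proof.* New partnerships arise only through hops. A runner whose next token is at distance at least $4w$ gains no partner by hopping. So a new partnership joins a live runner to a live trap, neither of which had a partner.

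Partners do not move, and neither is deleted while the other is live. Requests 1 and 2 remain in force until they are served. Hence two partners both become spent and are both deleted, and a spent token with no partner is deleted. This proves (a). It also shows that an active token is deleted only after becoming the partner of an active token.

For (b), call the runner $R$ and the trap $T$, and induct on the number of tokens initially between them. Both are live and without a partner, so neither has ever had one, and $T$ is active. The active tokens initially between them have all been deleted, so they became partners of one another. By induction, applied just before each of these partnerships formed, they did so in matched pairs. Therefore $R$ is matched with $T$.

For (c), take a matched pair $R,T$ and induct in the same way. By (b), each can become a partner only of the other. By (a) and induction, the tokens between them are all deleted in finite time. From then on $R$ is free until it becomes the partner of $T$.

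It remains to see that $R$ hops in finite time from each position $a$ at which it is free in this period. By Lemma 3, no other token changes $K(a)$. Once $R$ is clear, it stays clear and no other token changes $[a-2n,a-1]$. So other tokens can alter the request of $R$ at most once, by making it clear. Each stage ends after finitely many served requests, and every clock rings infinitely often. Thus $R$ keeps hopping until it is the partner of $T$. ∎

**Corollary 1.** *The probability that there is a token at position $0$ at time $t$ tends to $0$.*

*Proof.* By Lemma 2 and translation invariance, this probability equals
$$\sum_a\Pr[\text{a token starts at }a\text{ and is at }0\text{ at time }t]
=\sum_a\Pr[\text{a token starts at }0\text{ and is at }-a\text{ at time }t].$$
The right side is the probability that a token starts at $0$ and is not deleted by time $t$. It tends to $0$ by Lemma 5 and Proposition 1. ∎

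### 4.3 Independence and Consensus

Fix a positive integer $h$. A *seed* is an interval $[l,r]$ of $2h+2w$ cells such that, at time $0$, the larger interval $[l-5w,r+5w]$ meets no token and holds only $c$'s. Arbitrarily long runs of $c$ occur, and no codeword is constant, so seeds exist almost surely. Take the seed with the least $l\ge0$.

Let $(R_1,T_1),(R_2,T_2),\dots$ be the matched pairs enclosing $[l-5w,r+5w]$, listed from the inside out. Write $\alpha_j$ and $\beta_j$ for the initial positions of $R_j$ and $T_j$, and $s_j$ for the signal of $R_j$. Since tokens are disjoint,
$$\alpha_j\le l-5w-jw,\qquad \beta_j\ge r+5w+j.\tag{2}$$

A runner *takes* a cell $x$ when it ends a read stage at a position $a$ with $x\in K(a)$. It *releases* $x$ when it ends a restore stage at a position $a$ with $x\in J(a)$. Between these two moments its position lies in $[x-2n,x+n]$.

**Lemma 6.** *The runner $R_j$ takes and releases every cell $x\in[l-j,r+j]$. When it releases $x$, that cell holds the letter given by (1).*

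*Proof.* The runner visits the positions $\alpha_j+in$, $i\geq 0$, until it is within distance less than $2w$ of $\beta_j$. At each position with $i\ge1$ from which it hops, it goes through all three stages.

Let $a=\alpha_j+in$ be the position with $x\in J(a)$. By (2), we have $i\ge5$ and $\beta_j-a>2w$. So $R_j$ takes $x$ at one of the earlier positions with index at least $1$, and releases $x$ at $a$.

By Lemma 3(c), the runner is clear throughout its stays at $a-n$ and at $a$. It leaves a simple word on $J(a-n)$, and this word does not change while the runner is at $a$. Two adjacent simple words have at most three pairs of adjacent unequal letters, whereas a codeword has at least four. A codeword ending in $J(a)$ would lie within $J(a-n)\cup J(a)$. So the word (1) is not replaced by zeros. ∎

We now define the two ends of the block that we follow. Set $l_0=l$ and $r_0=r$. Let $b_j$ be the letter at index $r_{j-1}+1$ in the record $U$ that $R_j$ holds when it releases $r_{j-1}$. Put
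$$r_j=r_{j-1}+\begin{cases}+1&\text{if }s_j=c,\\-1&\text{if }s_j=b_j\ne c,\\0&\text{otherwise.}\end{cases}\tag{3}$$
Symmetrically, let $b'_j$ be the letter at index $l_{j-1}-1$ in the record that $R_j$ holds when it releases $l_{j-1}$. Then $l_j$ equals $l_{j-1}-1$ if $s_j=c$, equals $l_{j-1}+1$ if $s_j=b'_j\neq c$, and equals $l_{j-1}$ otherwise.

Both $l_j$ and $r_j$ lie in $[l-j,r+j]$, so Lemma 6 makes this definition meaningful for every $j$. Let $I_j=[l_j,r_j]$.

**Lemma 7.** *Suppose that every $I_j$ has at least $2w$ cells. Then, for every $j\ge1$, each cell of $I_j$ holds $c$ from its release by $R_j$ until it is taken by $R_{j+1}$.*

*Proof.* We induct on $j$, in three steps.

*Each $x\in I_{j-1}$ holds $c$ when $R_j$ takes it.* Let $j=1$. Tokens starting to the right of the seed never change $[l,r]$, by Lemma 3(a). Tokens between $R_1$ and the seed are inert or matched among themselves, so they change only cells left of $l$. Neither $R_1$ nor the tokens behind it change $x$ before $R_1$ takes it. So $x$ still holds its initial value $c$.

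Let $j>1$. When $R_j$ takes $x$, it is free at a position $a$ with $x\le a+2n$. If $R_{j-1}$ still exists, its position is at least $a+3w>x+n$. Whether or not it exists, it has therefore released $x$, and the induction hypothesis applies.

*Each $x\in I_j$ holds $c$ when $R_j$ releases it.* We claim that the record $U$ of $R_j$ always equals $c$ at those of its indices that lie in $I_{j-1}$. At the first two positions of $R_j$ there are no such indices, by (2).

Each later record is $\kappa(u)$ for the word $u$ of the preceding read stage. By the claim for the preceding record and by the first step, $u$ equals $c$ on $I_{j-1}$. The window of $u$ has $2w$ cells, so $I_{j-1}$ meets it in a prefix or a suffix, possibly empty or the whole window. The summary preserves these letters, which proves the claim.

Now apply (1). If $s_j=c$, every cell with a neighbor in $I_{j-1}$ receives $c$. If $s_j\ne c$, every cell of $I_{j-1}$ receives $c$, except that $r_{j-1}$ does not when $b_j=s_j$, and $l_{j-1}$ does not when $b'_j=s_j$. In all cases $I_j$ receives $c$.

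*The cell $x$ is then unchanged until $R_{j+1}$ takes it.* By Lemma 3(b), the tokens to the right of $R_j$ do not change it, and $R_j$ works only farther to the right. The tokens between $R_{j+1}$ and $R_j$ are inert or matched among themselves, so they change only cells less than $\alpha_j$. Finally, neither $R_{j+1}$ nor the tokens behind it change $x$ before $R_{j+1}$ takes it. ∎

To use (3), we need $s_j$ to be independent of $b_j$. This requires an argument, because a runner's signal affects its speed.

Let $\mathcal F_j$ be generated by the clocks, the initial token positions, and all initial letters other than $s_{j+1},s_{j+2},\dots$. The seed and the matching are determined without looking at any signal. By Lemma 4, $s_j$ has law $\pi$ and is independent of $\mathcal F_{j-1}$.

**Lemma 8.** *The record held by $R_j$ at each of its positions is $\mathcal F_{j-1}$-measurable. Consequently, so are $l_{j-1}$, $r_{j-1}$, $b_j$ and $b'_j$.*

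*Proof.* Call the tokens strictly between $R_j$ and $T_j$ *inner*. Consider an auxiliary process with the same initial configuration and clocks, in which only the requests of inner tokens are served.

The request of an inner token at $b$ depends only on the following data:

- its own word, and the flag of its partner if it has one;
- if it is a live runner with no partner, the position, type and flag of the next token, and whether the runner is clear;
- the cells $[b-2n,b-1]$ if it is a clear runner, and the cells $K(b)$ if it is a free runner.

The partner and the next token in this list are inner. The cells in the list lie strictly between $\alpha_j+n$ and $\beta_j$. So the auxiliary process changes cells in a way that does not depend on $s_j,s_{j+1},\dots$.

We check that inner tokens act identically in the true process. By Proposition 1(b), $R_j$ is free at $a$ only when all remaining inner tokens are at positions at least $a+4w$. Until it is first free, it stays at $\alpha_j$. Afterwards it is more than $3w$ behind every inner token, in both processes. So the test of being clear has the same outcome in both.

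Next, consider the cells inspected by an inner token at $b$. They are all at least $b-2n$. Every change made so far by $R_j$ is at a cell less than $b-2n$. The tokens behind $R_j$ change only cells left of its position, which is either $\alpha_j$ or less than $b-3w$. The trap $T_j$ and the tokens beyond it change only cells at least $\beta_j$. None of these changes affects an inspected cell. By induction on updates, the inner tokens do the same things at the same times in both processes.

When $R_j$ takes a cell, only inner tokens can have changed that cell. By Lemma 3(b), they never change it again. So $R_j$ reads the cell's final value in the auxiliary process, regardless of when it arrives. That value is $\mathcal F_{j-1}$-measurable.

The records of $R_j$ are computed from these values and from its initial registers and progress bits. Its signal is not used. This proves the first assertion, and the second follows from (3) by induction. ∎

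The last ingredient is an all-time version of the biased walk estimate in [2].

**Lemma 9.** *Let $(Z_j)$ be adapted to $(\mathcal F_j)$, with $Z_0=0$, $|Z_j-Z_{j-1}|\le1$ and $\mathbb E[Z_j-Z_{j-1}\mid\mathcal F_{j-1}]\ge\gamma$. Then*
$$\Pr\big[Z_j\le \gamma j/2-h\text{ for some }j\ge1\big]\le 8\gamma^{-2}e^{-\gamma h/2}.$$

*Proof.* Subtracting the conditional means gives a martingale $M_j\le Z_j-\gamma j$. Given the past, each of its increments lies in an interval of length $2$. By the Azuma–Hoeffding inequality,
$$\Pr[M_j\le-\gamma j/2-h]\le \exp\!\Big(-\frac{(\gamma j/2+h)^2}{2j}\Big)\le e^{-\gamma h/2}\,e^{-\gamma^2j/8}.$$
Sum over $j\ge1$. ∎

*Proof of Theorem 1.* By Lemma 8 and (3), given $\mathcal F_{j-1}$, the right end advances with probability $\pi_c$ and retreats with probability at most $\pi_c-\gamma$. The same holds for the left end. Apply Lemma 9 to $r_j-r$ and to $l-l_j$. With probability at least $1-16\gamma^{-2}e^{-\gamma h/2}$,
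$$r_j>r-h+\gamma j/2\quad\text{and}\quad l_j<l+h-\gamma j/2\qquad\text{for all }j\geq 1.$$

On this event every $I_j$ has at least $2w$ cells, and any given cell $v$ lies in $I_j$ for all $j$ from some $j_0$ on. Let $\tau<\infty$ be the time at which $R_{j_0}$ releases $v$. Only finitely many runners pass $v$ in bounded time, since each passage uses a clock ring near $v$.

By Lemma 7, after time $\tau$ the cell $v$ holds $c$, except possibly between being taken and being released by some $R_j$. At such times there is a token with position in $[v-2n,v+n]$. By Corollary 1, the probability of such a token at time $t$ tends to $0$. Hence
$$\limsup_{t\to\infty}\Pr[C^t(v)\ne c]\le16\gamma^{-2}e^{-\gamma h/2}.$$
The process does not depend on $h$, so we may let $h\to\infty$. The radius of the rule is $6w$, which is $306$ for $q=2$. ∎

The subgroup reduction of [1] carries the result to other networks. A rule on a group reads the opinions at $vg$, for $g$ in a fixed finite set.

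**Corollary 2.** *For every $q\geq 2$, every countable group with an element of infinite order has an asynchronous plurality classifier. In particular this holds for $\mathbb Z^d$, for all $d\ge1$.*

*Proof.* Let $g$ have infinite order. Let cell $v$ apply $f$ to the opinions at $vg^i$ for $|i|\le 6w$. On each coset $v\langle g\rangle$ this is the process of Theorem 1. ∎

## 5 Conclusion

Agents on a line can identify the most likely of $q$ opinions using local, asynchronous updates and no memory beyond those opinions. The drift that expansion supplies in [2] comes here from a thinning stream of independent signals.

Three questions remain. First, our convergence is in law, as the problem of [1] asks, and runners pass each cell infinitely often. Is there an asynchronous rule under which every cell almost surely settles on $c$ forever? Second, how small can the radius be, and does any natural asynchronous rule classify on the line? Third, among infinite finitely generated groups, Corollary 2 leaves only the torsion groups. There a runner cannot travel by repeating a fixed step, so a different construction is needed.
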